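\documentclass[11pt,letterpaper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Tur\'an's irreducibility problem]{Tur\'an's irreducibility problem for polynomials whose roots do not all cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tur\'an asked whether every integer polynomial lies within a bounded distance of an irreducible polynomial of no larger degree. We give an affirmative answer for all polynomials of degree $n$ and height $H$ which have at least $n^{\varepsilon}$ complex roots that are not close to being multiple. The bound depends neither on the degree, nor on the height, nor on the factorization of the leading coefficient. In particular, the answer is affirmative when the discriminant exceeds $H^{(3/2+\varepsilon)n}$, and when the leading or the constant coefficient is at most $H^{1-\varepsilon}$. Polynomials of very large height whose roots almost all cluster are not covered. For large heights, the proof turns the factors of sparse perturbations into almost orthogonal vectors for an adelic pairing. For the remaining heights, it uses a smoothed prime ideal theorem and the recent zero-free half-plane for Dedekind zeta functions.
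\end{abstract}

\maketitle

\section{Introduction}

Gaps between consecutive primes can be arbitrarily long. In the 1960s, Tur\'an asked whether the irreducible polynomials behave differently (see \cite{Sch67} and the survey \cite{Fil}). We begin with the notation needed to state his question.

Let $f=a_nx^n+\dots+a_0\in\Z[x]$ have degree $n\geq1$. Its height and its length are
\[
H=H(f)=\max_i|a_i|\quad\text{and}\quad \|f\|_1=\sum_i|a_i|.
\]
Irreducibility is always meant over $\Q$. We put
\[
\dd(f)=\min\{\|f-g\|_1 : g\in\Z[x]\text{ irreducible of degree }n\}.
\]
Tur\'an's problem asks for an absolute constant $C$ such that every $f$ is within distance $C$ of an irreducible polynomial of degree at most $n$. Thus it suffices to bound $\dd(f)$. Adjusting the coefficients until Eisenstein's criterion applies at $2$ gives
\begin{equation}\label{eisenstein}
\dd(f)\leq n+2.
\end{equation}

Only $n^{O(1)}$ polynomials lie within a bounded distance of $f$, whereas $H$ is arbitrary. The effective forms of Hilbert's irreducibility theorem and of the prime ideal theorem deteriorate as $H$ grows. This article develops a method which does not. It is governed by the position of the complex roots of $f$. Write $\jb{z}=\max(1,|z|)$. For a simple root $\alpha$ of $f$, let
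\begin{equation}\label{def-Delta}
\sigma(\alpha)=\min\Big(\jb{\alpha},\ \min_{\alpha'\neq\alpha}|\alpha-\alpha'|\Big)
\quad\text{and}\quad
\Delta(\alpha)=|f'(\alpha)|\,\sigma(\alpha),
\end{equation}
where $\alpha'$ runs over the other roots. Roughly, $\Delta(\alpha)$ is the size of the constant that can be added to $f$ before $\alpha$ is confused with another root. We define
\begin{equation}\label{def-J}
J(f)=\Big(\sum_{\alpha\ \mathrm{simple}}\big(\log^+\Delta(\alpha)\big)^2\Big)^{1/2}.
\end{equation}
For a typical polynomial of large height, $J(f)$ is about $\sqrt n\log H$. Our main result needs much less.

\begin{theorem}\label{main}
Let $0<\varepsilon\leq\frac12$. There is a constant $C(\varepsilon)$ such that $\dd(f)\leq C(\varepsilon)$ for every $f\in\Z[x]$ of degree $n$ and height $H$ which satisfies
\begin{equation}\label{cond-J}
J(f)\geq n^{\varepsilon}\log H
\end{equation}
or
\begin{equation}\label{cond-H}
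\log H\leq n^{1/\varepsilon}.
\end{equation}
Moreover, if \eqref{cond-J} holds, if $\log H\geq n^6$, and if $n$ is large in terms of $\varepsilon$, then
\begin{equation}\label{explicit}
\dd(f)\leq 1000+\lceil 16/\varepsilon\rceil .
\end{equation}
\end{theorem}

For example, when $n$ is large, \eqref{cond-J} holds as soon as $n^{3\varepsilon}$ of the roots satisfy $\Delta(\alpha)\geq H^{\varepsilon}$. Nothing is required of the other roots. In Section \ref{sec-proofs} we deduce three criteria which do not mention $J(f)$. In each of them $0<\varepsilon\leq\frac12$, and $C(\varepsilon)$ denotes a constant depending only on $\varepsilon$.

\begin{corollary}\label{cor-disc}
If $|\disc f|\geq H^{\frac32 n+n^{1/2+\varepsilon}}$, then $\dd(f)\leq C(\varepsilon)$.
\end{corollary}

Recall that the discriminant is a form of degree $2n-2$ in the coefficients.

\begin{corollary}\label{cor-crit}
If $|f(c)|\geq H^{\varepsilon}$ for at least $(\frac12+\varepsilon)n$ of the zeros $c$ of $f'$, counted with multiplicity, then $\dd(f)\leq C(\varepsilon)$.
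\end{corollary}

\begin{corollary}\label{cor-coeff}
If $\min(|a_0|,|a_n|)\leq H^{1-\varepsilon}$, then $\dd(f)\leq C(\varepsilon)$.
\end{corollary}

The last corollary contains the case of monic polynomials.

\begin{remark}\label{rem-open}
These results fall short of a complete solution of Tur\'an's problem. They reduce it, for any fixed $\varepsilon$, to the polynomials which simultaneously satisfy
\[
\log H>n^{1/\varepsilon},\qquad |a_0|,|a_n|>H^{1-\varepsilon},\qquad J(f)<n^{\varepsilon}\log H .
\]
An example that we cannot treat is obtained by rounding the coefficients of $\lambda^n(x-\sqrt2)^n$ to integers, where the real number $\lambda$ is very large in terms of $n$.
\end{remark}

\begin{remark}
For $\log H\geq n^6$, the bound under \eqref{cond-J} and the three corollaries use no information about zeros of zeta functions. The lower range of heights, and the bound under \eqref{cond-H}, use the zero-free half-plane quoted as Theorem \ref{thm-zfr}. That result is recent and is at present available in preprint form.
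\end{remark}

\subsection{A history of Tur\'an's problem}
Schinzel \cite{Sch70} showed that distance $3$ suffices if the degree is allowed to increase. His irreducible polynomial has degree less than $\exp((5n+7)(\sum_i a_i^2+3))$. Banerjee and Filaseta \cite{BF} obtained a bound for the degree which is linear in $n$ but still exponential in $\sum_i a_i^2$. In \cite{Sch67}, Schinzel related a version of the question to covering systems of congruences.

The original problem has mostly been studied by computation over small finite fields. This began with B\'erczes and Hajdu \cite{BH}, and Filaseta and Mossinghoff \cite{FM} showed that distance $5$ suffices for $n\leq40$. The closest result that is uniform in the height is due to Gy\H{o}ry \cite{Gy}. He proved that $f+b$ is irreducible for some integer $b$ bounded in terms of $n$ and of the number of prime factors of $a_n$. Under \eqref{cond-J}, and at the cost of changing boundedly many coefficients, Theorem \ref{main} removes both dependencies.

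For random polynomials with bounded coefficients, Breuillard and Varj\'u \cite{BV} proved irreducibility with high probability under the Riemann hypothesis for Dedekind zeta functions, building on ideas of Konyagin \cite{Kon}.

\subsection{Remarks about the method}

\begin{remark}
For {\bf large heights}, suppose that many sparse perturbations $f+u$ of small degree $m$ are reducible. Each factorization gives a divisor of degree zero on the projective line. The product formula shows that these divisors are almost orthogonal for a positive semi-definite pairing. The primes dividing $a_n$, however many there are, only contribute to the positive part. The defect in orthogonality is proportional to $m$ and not to $n$ (Lemma \ref{lem-Q}). On the other hand, each root with large $\Delta(\alpha)$ gives a direction in which the divisors are correlated. These two facts are incompatible when $J(f)$ is much larger than $m\log H$.

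The pairing is a truncation of the energy pairing used in \cite{BR,FRL}. The geometric model for the argument is Stein's bound \cite{St} for the number of reducible fibres of a polynomial. The final comparison of traces is a standard device for matrices close to diagonal ones (see \cite{Al}).
\end{remark}

\begin{remark}
For {\bf small heights} we follow Breuillard and Varj\'u \cite{BV}. The number of irreducible factors of a polynomial is its average number of roots modulo primes. We estimate the latter on average over sparse perturbations by means of Bourgain's bound for exponential sums.
\end{remark}

\section{Notation and parameters}\label{sec-notation}

\subsection{Heights of divisors}
In Sections \ref{sec-notation} to \ref{sec-count}, sums over $p$ run over all places of $\Q$, including $p=\infty$. For each $p$ we fix an extension of $|\cdot|_p$ to $\overline{\Q}$, and we write $\jb{z}_p=\max(1,|z|_p)$. We put $c_\infty=2$, and $c_p=1$ for finite $p$. Let
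\[
\delta_p(z,y)=\log\frac{\jb{z}_p\jb{y}_p}{|z-y|_p},\qquad \delta_p(z,\infty)=\log\jb{z}_p .
\]
Since $\jb{y}_p\leq c_p\max(\jb{z}_p,|z-y|_p)$, we have
\begin{equation}\label{delta-upper}
\delta_p(z,y)\leq\log\frac{c_p\jb{z}_p^2}{\min(\jb{z}_p,|z-y|_p)} .
\end{equation}

We view finite multisets of points as formal sums, and we extend functions of two points bilinearly. For a Galois-stable multiset $S\subset\overline{\Q}$, let
\[
h(S)=\sum_p\sum_{z\in S}\log\jb{z}_p .
\]
If $S$ and $S'$ are Galois-stable and disjoint, then $\prod_{z\in S,y\in S'}(z-y)\in\Q^\times$, and the product formula gives
\begin{equation}\label{product}
\sum_p\delta_p(S,S')=|S'|\,h(S)+|S|\,h(S').
\end{equation}
For a non-zero $F\in\Z[x]$ of degree at most $n$, we denote by $Z(F)$ its multiset of roots and by $M(F)$ its Mahler measure. We recall that
\begin{equation}\label{mahler}
h(Z(F))\leq\log M(F)\quad\text{and}\quad 2^{-n}H(F)\leq M(F)\leq\sqrt{n+1}\,H(F).
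\end{equation}
Throughout, $L=\log H(f)$.

\subsection{Introducing a sparse perturbation}
Let $m\geq1$ and $\ell\geq3$ be integers. We consider the random polynomial
\begin{equation}\label{def-u}
u=t+x^{b_1}+\dots+x^{b_\ell},
\end{equation}
where $t$ is uniform in $\{1,\dots,1000\}$, each $b_i$ is uniform in $\{1,\dots,m\}$, and all are independent. Thus $u\neq0$, $\deg u\leq m$, and $\|u\|_1\leq1000+\ell$.

\section{Preliminary results}

\subsection{Quoted results}
The first statement extends to all number fields the zero-free half-plane for Dirichlet $L$-functions of \cite{OAI}. See Liu \cite{Liu}, and also the result of Cureton and Thorner reported in \cite{FSW}. The value of $\sigma_0$ plays no role here.

\begin{theorem}\label{thm-zfr}
There is an absolute constant $\sigma_0\in[\frac12,1)$ such that, for every number field $E$, the function $\zeta_E(s)$ has no zero with $\operatorname{Re}s>\sigma_0$.
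\end{theorem}

The second is due to Bourgain \cite{Bou}; see also the section on incomplete sums in \cite{Kur}.

\begin{theorem}\label{thm-bourgain}
For each $\eta>0$ there is $\eta'>0$ with the following property. Let $p$ be a prime which is large in terms of $\eta$, let $m>p^{\eta}$, and let $\alpha\in\F_p^\times$ have order at least $m$. Then, for every $\xi\in\F_p^\times$,
\[
\Big|\sum_{b=1}^m e^{2\pi i\xi\alpha^b/p}\Big|\leq m\,p^{-\eta'} .
\]
\end{theorem}

The third is a special case of the theorem of Evertse, Schlickewei and Schmidt \cite{ESS}.

\begin{theorem}\label{thm-ess}
Let $\beta,c\in\C^\times$ and $j\geq1$. The number of solutions of $x_1+\dots+x_j=c$ with all $x_i\in\beta^{\Z}$, and with no vanishing non-empty subsum, is bounded in terms of $j$ only.
\end{theorem}

\subsection{Avoiding prescribed roots}

\begin{lemma}\label{lem-avoid}
Let $f\in\Z[x]$ and let $u$ be as in \eqref{def-u}.
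\begin{enumerate}
\item If $m$ exceeds an absolute constant, then with probability at least $\frac34$ the polynomial $f+u$ vanishes neither at $0$ nor at any root of unity of degree at most $2m$.
\item If $\beta\in\C^\times$ is not a root of unity, then $\PP\big(f(\beta)+u(\beta)=0\big)\ll_\ell m^{-\ell/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By varying $t$ alone, we see that $f+u$ vanishes at any given point with probability at most $1/1000$.

Let $\zeta$ have order $d$, and put $q=\frac1d+\frac1m$. Then $\zeta^{b_i}$ takes each value with probability at most $q$. A non-zero complex number is an ordered sum of two numbers of modulus one in at most two ways. So $\zeta^{b_1}+\zeta^{b_2}$ takes each non-zero value with probability at most $2q^2$, and the value zero with probability at most $q$. Hence $\zeta^{b_1}+\zeta^{b_2}+\zeta^{b_3}$ takes each value with probability at most $3q^2\leq 6d^{-2}+6m^{-2}$.

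It is enough to consider one $\zeta$ of each order, and $O(m^{3/2})$ orders satisfy $\varphi(d)\leq2m$. We use the first bound at $0$ and for $d\leq100$, and the second one for $d>100$. The probability of failure is at most $\frac{101}{1000}+\frac{6}{100}+O(m^{-1/2})\leq\frac14$.

(2) Fix $t$. Given a solution of $\sum_i\beta^{b_i}=-f(\beta)-t$, split the indices into minimal vanishing subsums and a remainder, possibly empty, with no vanishing subsum. There are $O_\ell(1)$ splittings. By Theorem \ref{thm-ess}, the exponents in the remainder can be chosen in $O_\ell(1)$ ways. In a minimal vanishing subsum, once one exponent is chosen, the same theorem leaves $O_\ell(1)$ choices for the others. There are at most $\ell/2$ such subsums, so there are $O_\ell(m^{\ell/2})$ solutions.
\end{proof}

\subsection{A large family of coprime perturbations}

\begin{lemma}\label{lem-family}
Let $0<\varepsilon\leq\frac12$, $m=\lfloor n^{\varepsilon/2}\rfloor$, $\ell=\lceil16/\varepsilon\rceil$ and $C_0=1000+\ell$. Let $f$ have degree $n$, large in terms of $\varepsilon$, and suppose that $L\geq n^6$. Then there is a set $\mathcal U\subset\Z[x]$ of $n^7$ polynomials, of degree at most $m$ and length at most $C_0$, such that $f$ and the $f+u$ with $u\in\mathcal U$ are pairwise coprime in $\Q[x]$.
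\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of complex numbers $\beta$ with the following two properties: $\beta$ is a root of $f+u$ for some $u$ of the form \eqref{def-u}, and $\beta$ is a root of a non-zero integer polynomial of degree at most $m$ and length at most $2C_0$.

We claim that $|\mathcal R|\leq n$. Each $\beta\in\mathcal R$ satisfies $|\beta|\leq2C_0$ and $|f(\beta)|\leq C_0(2C_0)^m$. Two distinct elements of $\mathcal R$ are roots of a squarefree integer polynomial of degree at most $2m$ and measure at most $4C_0^2$. By Mahler's root separation bound \cite{Mah}, their distance is at least $(2m)^{-m-1}(2C_0)^{-4m}\geq e^{-n}$. If $\mathcal R$ had $n+1$ elements, Lagrange interpolation would give
\[
H\leq(n+1)\,C_0(2C_0)^m(1+2C_0)^ne^{n^2}<e^{n^6},
\]
a contradiction.

By Lemma \ref{lem-avoid}, $f+u$ has a root in $\mathcal R$ with probability at most $\frac14+O_\ell(nm^{-\ell/2})\leq\frac12$. So at least $m^\ell/(2\,\ell!)\geq n^7$ distinct polynomials $u$ are such that $f+u$ has no root in $\mathcal R$. We let $\mathcal U$ consist of $n^7$ of them. If $u\in\mathcal U$ and $v\in\mathcal U\cup\{0\}$ are distinct, a common root of $f+u$ and $f+v$ would be a root of $u-v$, and hence would lie in $\mathcal R$.
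\end{proof}

\section{A positive pairing for the roots of the perturbations}\label{sec-pairing}

In this section and the next, we make the following assumptions.
\begin{itemize}
\item The constant $C_0$ is fixed, $n$ is large in terms of $C_0$, $1\leq m\leq\sqrt n$, and $L\geq n^6$.
\item The set $\mathcal U\subset\Z[x]$ consists of $n^7$ polynomials of degree at most $m$ and length at most $C_0$.
\item The polynomials $f$ and $f+u$, for $u\in\mathcal U$, are pairwise coprime.
\end{itemize}
We write $Z_u=Z(f+u)$. By \eqref{mahler},
\begin{equation}\label{hZ}
h(Z(f))\leq2L\quad\text{and}\quad h(Z_u)\leq 2L .
\end{equation}

\subsection{Defining the pairing}
Let $R$ be the set formed by $\infty$ and the roots of $f$. Let $\Omega$ be the union of $R$ and of all the $Z_u$, and put $\kappa=\log(2|\Omega|)\leq9\log n$.

For finite $p$ we put $\lambda_p=\delta_p$. Then $e^{-\lambda_p}$ is the $p$-adic chordal distance, which is an ultrametric bounded by $1$. At infinity, the chordal distance
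\[
\chi(z,y)=\frac{|z-y|}{\sqrt{1+|z|^2}\sqrt{1+|y|^2}}\leq1
\]
lies between $\frac12e^{-\delta_\infty}$ and $e^{-\delta_\infty}$. For $z,y\in\Omega$, let $\chi^*(z,y)$ be the minimum, over all chains in $\Omega$ from $z$ to $y$, of the chordal length of the longest step. This is an ultrametric, and $\chi/|\Omega|\leq\chi^*\leq\chi$. We put $\lambda_\infty=-\log\chi^*$, so that
\begin{equation}\label{lambda-inf}
\lambda_\infty\geq0\quad\text{and}\quad\delta_\infty\leq\lambda_\infty\leq\delta_\infty+\kappa .
\end{equation}

For each place $p$ and each $\tau>0$, the condition $\lambda_p(z,y)>\tau$ is an equivalence relation on $\Omega$. Let $\mathcal C_p(\tau)$ be the set of those classes which meet $R$. For $z,y\in\Omega\setminus R$, we define
\[
\rho_p(z)=\max_{a\in R}\lambda_p(z,a)\quad\text{and}\quad K(z,y)=\sum_p\min\big(\lambda_p(z,y),\rho_p(z)\big).
\]
The points $z$ and $y$ lie in a common class of $\mathcal C_p(\tau)$ exactly when $\tau<\min(\lambda_p(z,y),\rho_p(z))$. Hence $K$ is symmetric. Moreover, for each real formal sum $D$ of points of $\Omega\setminus R$,
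\begin{equation}\label{K-positive}
K(D,D)=\sum_p\int_0^\infty\sum_{B\in\mathcal C_p(\tau)}D(B)^2\,d\tau\geq0,
\end{equation}
where $D(B)$ is the sum of the coefficients of $D$ at the points of $B$. For $z\neq y$, the part removed by the truncation is
\[
Q(z,y)=\sum_p\lambda_p(z,y)-K(z,y)=\sum_p\max\big(0,\lambda_p(z,y)-\rho_p(z)\big).
\]
It is symmetric and non-negative.

\subsection{Bounding the diagonal terms}

\begin{lemma}\label{lem-diag}
Let $u\in\mathcal U$ and $D=\sum_{z\in Z_u}d_z[z]$, where $|d_z|\leq1$. Then $K(D,D)\leq5n^2L$.
\end{lemma}

\begin{proof}
Since $\lambda_p\geq0$, we have $\rho_p(z)\leq\lambda_p(z,Z(f))+\lambda_p(z,\infty)$. By \eqref{product}, \eqref{hZ} and \eqref{lambda-inf},
\[
\sum_p\sum_{z\in Z_u}\rho_p(z)\leq4nL+2L+n(n+1)\kappa\leq5nL .
\]
It remains to note that $0\leq K(z,y)\leq\sum_p\rho_p(z)$ for each of the $n$ points $y\in Z_u$.
\end{proof}

\subsection{Bounding $Q$}
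The next lemma is where the small degree of the perturbations is used.

\begin{lemma}\label{lem-Q}
Let $u,v\in\mathcal U$ be distinct, and let $S\subseteq Z_u$ be Galois-stable. Then
\[
Q(S,Z_v)\leq m\,h(S)+n^3 .
\]
\end{lemma}

\begin{proof}
Fix $z\in S$ and a place $p$, and drop $p$ from the notation for absolute values. Let
\[
r=\min\Big(\jb z,\ \min_{\alpha\in Z(f)}|z-\alpha|\Big)>0 .
\]
We first check that
\begin{equation}\label{rho-lower}
\rho_p(z)\geq\log\frac{\jb z^2}{c_p\,r}.
\end{equation}
If $r\geq\jb z/c_p$, this follows from $\rho_p(z)\geq\delta_p(z,\infty)$. Otherwise $r=|z-\alpha|<\jb z/c_p$ for some root $\alpha$ of $f$. Then $\jb\alpha\geq\jb z/c_p$, and \eqref{rho-lower} follows from $\rho_p(z)\geq\delta_p(z,\alpha)$.

Combining \eqref{delta-upper}, \eqref{lambda-inf} and \eqref{rho-lower} with $r\leq\jb z$, we obtain for $y\in Z_v$
\begin{equation}\label{Q-local}
\max\big(0,\lambda_p(z,y)-\rho_p(z)\big)\leq\log^+\frac{r}{|z-y|}+(\kappa+\log4)\,\mathbf 1_{p=\infty}.
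\end{equation}
Let $F=f+v$, and note that $F(z)\neq0$. Jensen's formula if $p=\infty$, and the multiplicativity of the Gauss norm if $p$ is finite, give
\begin{equation}\label{jensen}
\sum_{y\in Z_v}\log^+\frac r{|z-y|}\leq\log\sup_{|x-z|\leq r}|F(x)|-\log|F(z)| .
\end{equation}
Suppose that $|x-z|\leq r$. Then $\jb x\leq c_p\jb z$, and $|x-\alpha|\leq c_p|z-\alpha|$ for every root $\alpha$ of $f$. Hence
\[
|f(x)|\leq c_p^n|f(z)|=c_p^n|u(z)| .
\]
As $u$ and $v$ have degree at most $m$, the supremum in \eqref{jensen} is at most $\jb z^m$ for finite $p$, and at most $2^{n+1}C_0\jb z^m$ for $p=\infty$.

We now sum over $z\in S$ and over $p$. The terms $\log|F(z)|$ cancel by the product formula, because $\prod_{z\in S}F(z)\in\Q^\times$. Thus \eqref{Q-local} and \eqref{jensen} yield
\[
Q(S,Z_v)\leq m\,h(S)+n\log(2^{n+1}C_0)+n^2(\kappa+\log4)\leq m\,h(S)+n^3. \qedhere
\]
\end{proof}

\subsection{The contribution of the isolated roots}
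For a simple root $\alpha$ of $f$, we put
\begin{equation}\label{def-omega}
\omega_\alpha=\max\big(0,\ \log\Delta(\alpha)-m\log\jb\alpha-n\big).
\end{equation}
We denote by $I$ the set of simple roots with $\omega_\alpha>0$.

\begin{lemma}\label{lem-isolated}
For each $\alpha\in I$ and each $u\in\mathcal U$ there is a simple root $z_{u,\alpha}$ of $f+u$ such that the sets $B_\alpha=\{z_{u,\alpha}:u\in\mathcal U\}$ satisfy
\[
K(D,D)\geq\sum_{\alpha\in I}\omega_\alpha D(B_\alpha)^2
\]
for every real formal sum $D$ of points of $\Omega\setminus R$.
\end{lemma}

\begin{proof}
Let $\alpha\in I$ and $\sigma=\sigma(\alpha)$. We put
\[
r_0=\frac{5C_0\jb\alpha^m}{|f'(\alpha)|}\quad\text{and}\quad r_1=\frac{\sigma}{2n}.
\]
Since $\omega_\alpha>0$, we have $r_0<5C_0e^{-n}\sigma<r_1$. If $r_0\leq|x-\alpha|\leq r_1$, then
\[
|f(x)|\geq|f'(\alpha)|\,|x-\alpha|\Big(1-\frac1{2n}\Big)^{n-1}\geq\frac52C_0\jb\alpha^m,
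\]
whereas $|u(x)|\leq C_0(1+\frac1{2n})^m\jb\alpha^m\leq2C_0\jb\alpha^m$. By Rouch\'e's theorem, $f+u$ has exactly one root $z_{u,\alpha}$ in the disc $|x-\alpha|<r_1$, and $|z_{u,\alpha}-\alpha|<r_0$. Hence
\[
\lambda_\infty(\alpha,z_{u,\alpha})\geq\tau_2:=\log\frac{\jb\alpha^2}{2r_0}.
\]
Every finite point $y$ of $\Omega$ outside $B_\alpha\cup\{\alpha\}$ satisfies $|y-\alpha|\geq r_1$. By \eqref{delta-upper} and \eqref{lambda-inf},
\[
\lambda_\infty(\alpha,y)\leq\tau_1:=\log\frac{2\jb\alpha^2}{r_1}+\kappa,
\]
and this also holds for $y=\infty$. So $B_\alpha\cup\{\alpha\}$ belongs to $\mathcal C_\infty(\tau)$ whenever $\tau_1<\tau<\tau_2$, and different $\alpha$ give different classes. Finally, $\tau_1>0$ and
\[
\tau_2-\tau_1=\log\Delta(\alpha)-m\log\jb\alpha-\log(40C_0n)-\kappa\geq\omega_\alpha .
\]
The lemma now follows from \eqref{K-positive}.
\end{proof}

\section{Bounding the number of reducible perturbations}\label{sec-count}

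\begin{proposition}\label{prop-large}
Under the assumptions of Section \ref{sec-pairing}, suppose that $f+u$ is reducible for every $u\in\mathcal U$. Then
\[
\Big(\sum_{\alpha\in I}\omega_\alpha^2\Big)^{1/2}\leq720\,mL .
\]
\end{proposition}

The proof occupies this section. For each $u$, let $S_u\subset Z_u$ be the multiset of roots of a rational factor of $f+u$ of degree between $1$ and $n/2$. For some $k$, at least $2n^6$ elements of $\mathcal U$ satisfy $|S_u|=k$, and we keep only these. We put $\theta=k/n$, so that
\begin{equation}\label{theta}
\frac1n\leq\theta\leq\frac12\quad\text{and}\quad n^2\kappa\leq n^3\leq\theta^2L .
\end{equation}

\subsection{Bounding the heights of the factors}

\begin{lemma}\label{lem-height}
Fewer than $n^4$ of the remaining $u$ satisfy $h(S_u)>60\,\theta L$.
\end{lemma}

\begin{proof}
Suppose that $n^4$ of them do. Let $\overline S$, $\overline Z$ and $\mu$ be the averages of $S_u$, $Z_u$ and $h(S_u)$ over these $n^4$ elements. Then $\mu>60\theta L\geq60L/n$.

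For $u\neq v$, we use \eqref{product} and \eqref{lambda-inf}. Together with $Q\geq0$, they give
\[
K(S_u,S_v)\leq k\,h(S_u)+k\,h(S_v)+n^3\quad\text{and}\quad K(Z_u,Z_v)\leq4nL+n^3 .
\]
Together with Lemma \ref{lem-Q}, they give
\[
K(S_u,Z_v)\geq(n-m)h(S_u)-n^3 .
\]
The terms with $u=v$ are non-negative, and those needed for the upper bounds are controlled by Lemma \ref{lem-diag}. Averaging, we find
\begin{align*}
K(\overline S,\overline S)&\leq2k\mu+n^3+5L/n^2\leq3k\mu,\\
K(\overline Z,\overline Z)&\leq4nL+n^3+5L/n^2\leq5nL,\\
K(\overline S,\overline Z)&\geq(1-n^{-4})\big((n-m)\mu-n^3\big)\geq n\mu/2 .
\end{align*}
By \eqref{K-positive}, the Cauchy--Schwarz inequality applies to $K$. It gives $n^2\mu^2/4\leq15kn\mu L$, that is $\mu\leq60\theta L$. This is a contradiction.
\end{proof}

We may therefore fix a set $\mathcal A\subset\mathcal U$ of exactly $N=n^6$ elements, all of which satisfy $|S_u|=k$ and $h(S_u)\leq60\theta L$.

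\subsection{Almost orthogonality}
For $u\in\mathcal A$, we introduce the divisor of degree zero
\[
D_u=S_u-\theta Z_u .
\]

\begin{lemma}\label{lem-orth}
For distinct $u,v\in\mathcal A$, we have
\[
-63\,\theta mL\leq K(D_u,D_v)\leq123\,\theta^2mL .
\]
In particular, $|K(D_u,D_v)|\leq63\,\theta mL$.
\end{lemma}

\begin{proof}
Both divisors have degree zero, so \eqref{product} gives $\sum_p\delta_p(D_u,D_v)=0$. By \eqref{lambda-inf} and \eqref{theta},
\[
|K(D_u,D_v)+Q(D_u,D_v)|\leq n^2\kappa\leq\theta^2L .
\]
We expand
\[
Q(D_u,D_v)=Q(S_u,S_v)-\theta Q(S_u,Z_v)-\theta Q(S_v,Z_u)+\theta^2Q(Z_u,Z_v).
\]
The four values of $Q$ on the right are non-negative, and $Q(S_u,S_v)\leq Q(S_u,Z_v)$. By Lemma \ref{lem-Q}, the first three are at most $61\theta mL$, and the last is at most $3mL$. The result follows since $\theta\leq\frac12$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-large}}
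For $\alpha\in I$, let $e_\alpha\in\mathbb R^{\mathcal A}$ be the vector whose coordinate at $u$ is $D_u(B_\alpha)$. This coordinate equals $1-\theta$ if $z_{u,\alpha}\in S_u$, and $-\theta$ otherwise. Let $x_\alpha$ be the proportion of $u\in\mathcal A$ such that $z_{u,\alpha}\in S_u$. We split $I$ into
\[
I_1=\{\alpha\in I:x_\alpha<\theta/2\}\quad\text{and}\quad I_2=I\setminus I_1 .
\]

To treat $I_1$, we apply Lemma \ref{lem-isolated} to $\overline D=\frac1N\sum_{u\in\mathcal A}D_u$. By Lemmas \ref{lem-diag} and \ref{lem-orth},
\[
\sum_{\alpha\in I}\omega_\alpha(x_\alpha-\theta)^2\leq K(\overline D,\overline D)\leq123\,\theta^2mL+\frac{5n^2L}{N}\leq124\,\theta^2mL .
\]
Therefore
\begin{equation}\label{I1}
\Big(\sum_{\alpha\in I_1}\omega_\alpha^2\Big)^{1/2}\leq\sum_{\alpha\in I_1}\omega_\alpha\leq496\,mL .
\end{equation}

To treat $I_2$, we compare the symmetric matrices
\[
G=\big(K(D_u,D_v)\big)_{u,v\in\mathcal A}\quad\text{and}\quad U=\sum_{\alpha\in I}\omega_\alpha e_\alpha e_\alpha^{T}.
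\]
The matrix $U$ is positive semi-definite, and so is $G-U$ by Lemma \ref{lem-isolated}. Hence
\[
\tr G^2-\tr U^2=\tr\big((G-U)(G+U)\big)\geq0 .
\]
By Lemmas \ref{lem-diag} and \ref{lem-orth}, and since $N=n^6$ and $\theta\geq1/n$,
\[
\tr G^2\leq N^2(63\,\theta mL)^2+N(5n^2L)^2\leq N^2(64\,\theta mL)^2 .
\]
For $\alpha\in I_2$ we have $e_\alpha\cdot e_\alpha\geq Nx_\alpha(1-\theta)^2\geq N\theta/8$. Thus
\[
\tr U^2=\sum_{\alpha,\alpha'\in I}\omega_\alpha\omega_{\alpha'}(e_\alpha\cdot e_{\alpha'})^2\geq\Big(\frac{N\theta}8\Big)^2\sum_{\alpha\in I_2}\omega_\alpha^2 .
\]
It follows that $\sum_{\alpha\in I_2}\omega_\alpha^2\leq(512\,mL)^2$. Together with \eqref{I1} and $496^2+512^2<720^2$, this proves the proposition. \qed

\section{Polynomials of small height}

In this section, $p$ denotes a prime number.

\begin{proposition}\label{prop-small}
Let $A\geq1$. If $\log H\leq n^A$, then $\dd(f)$ is bounded in terms of $A$.
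\end{proposition}

\subsection{A smoothed count of roots modulo primes}
We fix a smooth function $\phi\geq0$, compactly supported in $(1,2)$, with $\int\phi=1$. Its Mellin transform $\widetilde\phi$ is entire and decays rapidly in vertical strips. Let $E$ be a number field of degree $n_E$ and absolute discriminant $d_E$. For $X\geq2$, the explicit formula reads
\[
\sum_{\mathfrak p}\sum_{j\geq1}(\log \mathrm N\mathfrak p)\,\phi\Big(\frac{\mathrm N\mathfrak p^j}{X}\Big)=X-\sum_{\varrho}\widetilde\phi(\varrho)X^{\varrho},
\]
where $\varrho$ runs over all the zeros of $\zeta_E$. The trivial zeros contribute $O(n_E)$. The number of non-trivial zeros with $|\operatorname{Im}\varrho-T|\leq1$ is $O(\log d_E+n_E\log(|T|+2))$; see \cite[Lemma 5.4]{LO}, or \cite{DKN} for explicit constants. The terms in which $\mathrm N\mathfrak p^j$ is not prime contribute $O(n_E\sqrt X\log X)$. By Theorem \ref{thm-zfr},
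\begin{equation}\label{PIT}
\sum_{\mathrm N\mathfrak p\ \mathrm{prime}}(\log\mathrm N\mathfrak p)\,\phi\Big(\frac{\mathrm N\mathfrak p}{X}\Big)=X+O\big(X^{\sigma_0}(\log d_E+n_E)+n_E\sqrt X\log X\big).
\end{equation}

For $F\in\Z[x]$ of degree $n$, let $s(F)$ be its number of distinct irreducible factors. Let $\nu_p(F)$ be the number of $\alpha\in\F_p^\times$ of order greater than $n$ such that $F(\alpha)=0$. We choose
\[
X=n^{(A+4)/(1-\sigma_0)}\quad\text{and put}\quad \Psi(F)=\sum_p\nu_p(F)(\log p)\,\phi(p/X).
\]

\begin{lemma}\label{lem-Psi}
Suppose that $\log H(F)\leq2n^A$, and that $F$ vanishes neither at $0$ nor at a root of unity. Then $\Psi(F)\geq(s(F)-o(1))X$ as $n\to\infty$, uniformly in $F$.
\end{lemma}

\begin{proof}
Let $G_1,\dots,G_s\in\Z[x]$ be the distinct primitive irreducible factors of $F$, and let $E_i=\Q[x]/(G_i)$. Let $\mathcal D$ be the absolute value of the product of $\disc(G_1\cdots G_s)$ and the leading coefficient of $F$. Then $\prod_i d_{E_i}$ divides $\mathcal D$. Moreover $\mathcal D\leq n^nM(F)^{2n-1}$ by \cite{Mah}, so $\log\mathcal D\ll n^{A+1}$.

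If $p\nmid\mathcal D$, the number of distinct roots of $F$ in $\F_p$ is the total number of prime ideals of norm $p$ in the fields $E_i$. We sum \eqref{PIT} over these fields. The primes dividing $\mathcal D$ contribute $O(n\log\mathcal D)$.

It remains to discard the root $0$ and the roots of order $d\leq n$. The first occurs only if $p\mid F(0)$. There are at most $d$ roots of order $d$. They occur only if $p$ divides the non-zero integer $\prod_\zeta F(\zeta)$, where $\zeta$ runs over the complex roots of unity of order $d$, and this integer is at most $\|F\|_1^d$ in absolute value. The discarded roots therefore contribute $O(n^{A+3})$. Altogether,
\[
\Psi(F)\geq s(F)X-O\big(n^{A+1}X^{\sigma_0}+n\sqrt X\log X+n^{A+3}\big),
\]
and the error term is $o(X)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-small}}
By \eqref{eisenstein}, we may assume that $n$ is large in terms of $A$. We take $m=n-1$ and $\eta=\frac{1-\sigma_0}{2(A+4)}$, so that $m>p^\eta$ for $p\leq2X$. Let $\eta'$ be given by Theorem \ref{thm-bourgain}, let $\ell=\max(3,\lceil2/\eta'\rceil)$, and let $F=f+u$ with $u$ as in \eqref{def-u}.

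If $X\leq p\leq2X$ and $\alpha\in\F_p^\times$ has order greater than $n$, then Fourier inversion on $\F_p$ gives
\[
\PP\big(F(\alpha)=0\big)\leq\frac1p+p^{-\ell\eta'}\leq\frac1p+\frac1{p^2}.
\]
By the prime number theorem, the expectation of $\Psi(F)$ is at most $(1+o(1))X$.

Let $\mathcal E$ be the event that $F$ vanishes neither at $0$ nor at a root of unity. Since $n\leq2m$, Lemma \ref{lem-avoid} gives $\PP(\mathcal E)\geq\frac34$. By Lemma \ref{lem-Psi},
\[
2\,\PP(\mathcal E)-\PP(s(F)=1)\leq\mathbb E\big(s(F)\mathbf 1_{\mathcal E}\big)\leq1+o(1).
\]
Hence $\PP(s(F)=1)\geq\frac12-o(1)$.

Finally, if $s(F)=1$ and $F$ is reducible, then $\gcd(F,F')$ has degree at least $n/2$. For given $b_1,\dots,b_\ell$, this happens for at most one value of $t$. Indeed, $F'$ has degree $n-1$ and does not depend on $t$, while different values of $t$ give coprime polynomials $F$. So $F$ is irreducible with positive probability, and $\dd(f)\leq1000+\ell$. \qed

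\section{Bounds for the distance to an irreducible polynomial}\label{sec-proofs}

By \eqref{eisenstein} and Proposition \ref{prop-small}, we may assume throughout this section that $n$ is large in terms of $\varepsilon$ and that $L\geq n^6$.

\subsection{Proof of Theorem \ref{main}}
The case \eqref{cond-H} is Proposition \ref{prop-small}. Assume \eqref{cond-J}, and take $m$, $C_0$ and $\mathcal U$ from Lemma \ref{lem-family}. By \eqref{def-omega}, every simple root satisfies
\[
\log^+\Delta(\alpha)\leq\omega_\alpha+m\log\jb\alpha+n .
\]
Moreover $\sum_\alpha\log\jb\alpha\leq2L$ by \eqref{hZ}. If $f+u$ were reducible for every $u\in\mathcal U$, then Proposition \ref{prop-large} and the triangle inequality would give
\[
J(f)\leq720\,mL+2mL+n^{3/2}\leq723\,n^{\varepsilon/2}L<n^\varepsilon L .
\]
This contradicts \eqref{cond-J}. So some $f+u$ is irreducible. It has degree $n$, and $\|u\|_1\leq C_0$, which proves \eqref{explicit}. \qed

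\subsection{Proof of Corollary \ref{cor-disc}}
All the roots of $f$ are simple. Let $M=M(f)$. In the product $|f'(\alpha)|=|a_n|\prod_{\alpha'\neq\alpha}|\alpha-\alpha'|$, we use the bound $|\alpha-\alpha'|\leq2\jb\alpha\jb{\alpha'}$, either for every $\alpha'$ or for all but the nearest one. This gives
\[
|f'(\alpha)|\leq2^nM\jb\alpha^{n-2}\sigma(\alpha),
\quad\text{and so}\quad
\Delta(\alpha)\geq\frac{|f'(\alpha)|^2}{2^nM\jb\alpha^{n-2}} .
\]
We have $\prod_\alpha|f'(\alpha)|=|\disc f|/|a_n|^{n-2}$, $\prod_\alpha\jb\alpha=M/|a_n|$ and $|a_n|\leq M$. Hence
\[
\prod_\alpha\Delta(\alpha)\geq\frac{|\disc f|^2}{2^{n^2}M^{3n-4}} .
\]
By \eqref{mahler} and the hypothesis, $\sum_\alpha\log^+\Delta(\alpha)\geq2n^{1/2+\varepsilon}L-O(n^2)\geq n^{1/2+\varepsilon}L$. The Cauchy--Schwarz inequality now gives \eqref{cond-J}. \qed

\subsection{Proof of Corollary \ref{cor-crit}}\label{sec-crit}
We recall two classical facts. Let $P$ be a non-constant complex polynomial, let $Y>0$, and let $W$ be a connected component of $\{|P|<Y\}$.
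\begin{enumerate}
\item[(i)] The domain $W$ is simply connected. For some $r\geq1$, it contains exactly $r$ zeros of $P$ and $r-1$ zeros of $P'$, counted with multiplicity. This follows from the maximum principle and the Riemann--Hurwitz formula.
\item[(ii)] If $r=1$ and $y$ is the zero in $W$, then $P$ maps $W$ conformally onto the disc of radius $Y$. By Koebe's theorem, $W$ contains the open disc with centre $y$ and radius $Y/(4|P'(y)|)$.
\end{enumerate}

We take $P=f$ and $Y=H^\varepsilon$. By (i) and the hypothesis, there are more than $(\frac12+\varepsilon)n$ components. So at least $2\varepsilon n$ of them have $r=1$. Every root $\alpha$, except possibly one of smallest modulus, has another root within distance $2\jb\alpha$. By (ii), at least $2\varepsilon n-1$ roots therefore satisfy $\Delta(\alpha)\geq H^\varepsilon/8$. Thus $J(f)\geq n^{1/4}L$, and Theorem \ref{main} applies. \qed

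\subsection{Proof of Corollary \ref{cor-coeff}}
Here $f$ may have no simple root at all. We first separate its large roots by changing the leading coefficient.

\begin{lemma}\label{lem-split}
Let $f=\sum_{i\leq n}a_ix^i\in\Z[x]$, where $a_n=0$ is allowed. Suppose that $n$ is large in terms of $\varepsilon$, that $L\geq n^6$, and that $|a_n|\leq H^{1-\varepsilon}$. Let $T=\lceil20/\varepsilon\rceil+1$. Then there is an integer $t\in[1,T]$ such that $F=f+tx^n$ has degree $n$ and $J(F)\geq\frac13\varepsilon\sqrt n\,L$.
\end{lemma}

\begin{proof}
Let $P(y)=y^nf(1/y)$. It is non-constant because $|a_n|<H$. We give each $y\in\C^\times$ the weight $w(y)=\log^+(1/|y|)$. Since $P'$ has integer coefficients, its non-zero roots have total weight at most $\log M(P')\leq2L$.

The sets $V_t=\{|P+t|<\frac12\}$ are disjoint, and $a_n+t=0$ for at most one $t$. So we can choose $t\in[1,T]$ such that $a_n+t\neq0$ and such that the zeros of $P'$ in $V_t$ have total weight at most $2L/(T-1)\leq\varepsilon L/10$. We put $P_t=P+t$. As $|P_t(0)|\geq1$, we have $0\notin V_t$. By \eqref{mahler}, the roots $y_i$ of $P_t$ have total weight
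\begin{equation}\label{total-weight}
\log\frac{M(P_t)}{|a_n+t|}\geq\varepsilon L-n\log2-\log(T+1)\geq\frac34\,\varepsilon L .
\end{equation}

We claim that $w$ varies by at most $\log(16n^2)$ on each component of $V_t$. Suppose that a component contains points of moduli $r_1<r_2$. The real polynomial
\[
q(r)=|P_t(0)|\prod_i\Big(1-\frac r{|y_i|}\Big)
\]
satisfies $|q(|y|)|\leq|P_t(y)|$ for all $y$. By connectedness, $|q|<\frac12$ on $[r_1,r_2]$. With $\xi=\sqrt{r_1/r_2}$, Chebyshev's inequality for polynomials gives
\[
1\leq q(0)\leq\frac12\Big(\frac{1+\xi}{1-\xi}\Big)^n .
\]
This forces $\xi>1/(4n)$, which proves the claim.

By the claim and fact (i) of Section \ref{sec-crit}, the roots of $P_t$ lying in components with at least two roots have total weight at most
\[
2\cdot\frac{\varepsilon L}{10}+n\log(16n^2)\leq\frac{\varepsilon L}4 .
\]
In view of \eqref{total-weight}, the simple roots which are alone in their component have total weight at least $\varepsilon L/2$.

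Let $y$ be such a root with $|y|<1$, and put $r=1/(8|P'(y)|)$. By fact (ii), we have $r\leq|y|$, and every other root $y'$ of $P_t$ satisfies $|y-y'|\geq r$. The number $\alpha=1/y$ is a simple root of $F(x)=x^nP_t(1/x)$, and $|F'(\alpha)|=|\alpha|^{n-2}|P'(y)|$. The other roots of $F$ are the numbers $1/y'$ and possibly $0$. We have $|\alpha|\geq r|\alpha|^2$ and
\[
\Big|\alpha-\frac1{y'}\Big|\geq\frac{|y-y'|}{|y|\,(|y|+|y-y'|)}\geq\frac{r|\alpha|^2}2 .
\]
Thus, for the polynomial $F$, we get $\sigma(\alpha)\geq r|\alpha|^2/2$ and $\Delta(\alpha)\geq|\alpha|^n/16$. Summing over these roots gives
\[
\sum_\alpha\log^+\Delta(\alpha)\geq\frac{\varepsilon nL}2-n\log16\geq\frac{\varepsilon nL}3,
\]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Suppose that $|a_n|\leq H^{1-\varepsilon}$, and let $F$ be given by Lemma \ref{lem-split}. Then $L\leq\log H(F)\leq2L$, and so $J(F)\geq n^{1/4}\log H(F)$. Applying \eqref{explicit} with $\frac14$ in place of $\varepsilon$, we find an irreducible $g$ of degree $n$ such that
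\[
\|f-g\|_1\leq T+1064 .
\]
If instead $|a_0|\leq H^{1-\varepsilon}$, we apply the same argument to $x^nf(1/x)$, and then replace the resulting $g$ by $x^ng(1/x)$. This polynomial is again irreducible of degree $n$, and its distance to $f$ obeys the same bound. Corollary \ref{cor-coeff} follows. \qed

\begin{thebibliography}{99}

\bibitem{Al} N. Alon, \emph{Perturbed identity matrices have high rank: proof and applications}, Combin. Probab. Comput. 18 (2009), 3--15.

\bibitem{BR} M. Baker and R. Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem{BF} P. Banerjee and M. Filaseta, \emph{On a polynomial conjecture of P\'al Tur\'an}, Acta Arith. 143 (2010), 239--255.

\bibitem{BH} A. B\'erczes and L. Hajdu, \emph{Computational experiences on the distances of polynomials to irreducible polynomials}, Math. Comp. 66 (1997), 391--398.

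\bibitem{Bou} J. Bourgain, \emph{Mordell's exponential sum estimate revisited}, J. Amer. Math. Soc. 18 (2005), 477--499.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, \emph{Irreducibility of random polynomials of large degree}, Acta Math. 223 (2019), 195--249.

\bibitem{DKN} S. Das, H. Kadiri and N. Ng, \emph{An effective version of Chebotarev's density theorem}, arXiv preprint, 2025.

\bibitem{ESS} J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. (2) 155 (2002), 807--836.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006), 311--361.

\bibitem{Fil} M. Filaseta, \emph{Is every polynomial with integer coefficients near an irreducible polynomial?}, Elem. Math. 69 (2014), 130--143.

\bibitem{FM} M. Filaseta and M. J. Mossinghoff, \emph{The distance to an irreducible polynomial, II}, Math. Comp. 81 (2012), 1571--1585.

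\bibitem{FSW} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem{Gy} K. Gy\H{o}ry, \emph{On the irreducibility of neighbouring polynomials}, Acta Arith. 67 (1994), 283--294.

\bibitem{Kon} S. V. Konyagin, \emph{On the number of irreducible polynomials with $0,1$ coefficients}, Acta Arith. 88 (1999), 333--350.

\bibitem{Kur} P. Kurlberg, \emph{Bounds on exponential sums over small multiplicative subgroups}, arXiv:0705.4573.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977, 409--464.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Mah} K. Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. 11 (1964), 257--262.

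\bibitem{OAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Sch67} A. Schinzel, \emph{Reducibility of polynomials and covering systems of congruences}, Acta Arith. 13 (1967), 91--101.

\bibitem{Sch70} A. Schinzel, \emph{Reducibility of lacunary polynomials II}, Acta Arith. 16 (1970), 371--392.

\bibitem{St} Y. Stein, \emph{The total reducibility order of a polynomial in two variables}, Israel J. Math. 68 (1989), 109--122.

\end{thebibliography}

\end{document}
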